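\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\CC{\mathbb C}
\newcommand\cH{\mathcal H}
\newcommand\cP{\mathcal P}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\Mbar{\overline{\mathcal M}}
\newcommand\fp{\mathfrak p}
\newcommand\fm{\mathfrak m}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{Theorem}{Theorem}
\newtheorem*{Thm}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Example}{Example}

\begin{document}

\title[Components of strata in positive characteristic]
{Connected components of the strata of Abelian differentials
in positive characteristic}
\author{Claude}
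\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich and Zorich listed the connected components of the strata
of holomorphic $1$-forms on complex curves of genus $g$. We prove that
their list is valid over an algebraically closed field of
characteristic $p>0$ if and only if $p\ge g$. We also prove that in
every characteristic the strata have the expected dimension, and that
every differential lifts to characteristic zero with the same
multiplicities of zeroes and poles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Strata of Abelian differentials over the integers}

A \emph{type} of genus $g$ is a sequence of integers
$\mu=(k_1,\dots,k_n)$ with sum $2g-2$, where $n\ge1$ and $2g-2+n>0$.
We call it \emph{holomorphic} if all $k_i\ge0$, and \emph{meromorphic}
otherwise. For a pointed curve $(C,P_1,\dots,P_n)$ we write
$D=\sum k_iP_i$, and we denote by $K_C$ the dualizing sheaf.

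Let $\cM_{g,n}$ be the moduli stack of smooth pointed curves over
$\Z$. The line bundle $K_C(-D)$ defines a section of the universal
Jacobian. Let $\cP(\mu)\subset\cM_{g,n}$ be the closed substack where
this section vanishes. The trivializations of $K_C(-D)$, that is, the
differentials $\omega$ with divisor $D$, form a $\mathbb G_m$-torsor
$\cH^{num}(\mu)\to\cP(\mu)$. The \emph{stratum} $\cH(\mu)$ is the
quotient of $\cH^{num}(\mu)$ by the permutations of the points of equal
multiplicity. A subscript indicates a change of base. We put
$$
N(\mu)=\begin{cases}
2g-2+n&\text{if $\mu$ is holomorphic,}\\
2g-3+n&\text{if $\mu$ is meromorphic.}
\end{cases}
$$
Over $\CC$ the stack $\cP(\mu)$ is smooth of dimension $N(\mu)$,
see~\cite{P}, \cite{BCGGM2}.

For $g\ge2$ and positive $k_i$ the connected components of
$\cH(\mu)_\CC$ were found by M.~Kontsevich and A.~Zorich~\cite{KZ}. By
constructibility, their answer in a given genus persists in
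characteristic $p$ for all $p$ outside some finite set, about which
this argument says nothing. In this paper we determine the exceptional
set: it consists exactly of the primes $p<g$.

\subsection{Earlier work}

Over $\CC$ the classification of~\cite{KZ} has been extended in several
directions. E.~Lanneau~\cite{L} treated quadratic differentials,
C.~Boissy~\cite{B} meromorphic differentials, and A.~Calderon and
N.~Salter~\cite{CS} the strata over Teichm\"uller space. After the work
of D.~Chen and Q.~Gendron~\cite{CG}, the case of $k$-differentials was
completed by P.~Apisa and J.~Aygun~\cite{AA}. The last paper also gives
a new proof of the theorem of~\cite{KZ}, which is largely algebraic but
still uses flat cylinders.

D.~Chen and F.~Yu~\cite[Problem~3.1]{CY} ask for an algebraic proof
that would carry the classification to other fields. M.~M\"oller has
lectured on an approach through compactifications with a view to
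arbitrary characteristic~\cite{Mo}; we know of no written account.
Moduli of exact differentials in characteristic $p$ are studied by
M.~Hippold~\cite{Hi}.

We do not reprove the complex theorem. We use it and specialize, as
P.~Deligne and D.~Mumford~\cite{DM} did for $\cM_g$ and
W.~Fulton~\cite{F} did for Hurwitz spaces. Several of our tools are
adapted from characteristic zero. Twisted differentials and the global
residue condition come from~\cite{BCGGM1}, the dimension count leading
to star-shaped curves from G.~Farkas and R.~Pandharipande~\cite{FP},
and the toric charts of Section~\ref{ss:I-II} from
D.~Holmes~\cite{Ho}.

\section{Formulation of results}

Throughout the paper $\F$ is an algebraically closed field of
characteristic $p>0$, and $W$ is its ring of Witt vectors.

\subsection{Hyperelliptic loci and parity}

The two invariants used in~\cite{KZ} have algebraic definitions.

\begin{Definition}
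The \emph{hyperelliptic locus} of $\cH(2g-2)$ is the closed subset
where $h^0(2P_1)\ge2$. The \emph{hyperelliptic locus} of
$\cH(g-1,g-1)$ is the closed subset where $h^0(P_1+P_2)\ge2$.
\end{Definition}

In characteristic different from $2$, these loci consist of the
differentials
\begin{equation}
\label{eq:hyp}
\omega=dx/y\quad\text{on the curves}\quad y^2=f(x),
\end{equation}
where $f$ is monic and squarefree, of degree $2g+1$ and $2g+2$
respectively.

\begin{Definition}
When all $k_i$ are even, a differential is \emph{even} or \emph{odd}
according to the parity of $h^0(D/2)$.
\end{Definition}

By a theorem of D.~Mumford~\cite{Mu}, the parity is locally constant in
families over any base on which $2$ is invertible.

\subsection{Main results}

\begin{Theorem}
\label{th:main}
Let $p\ge g\ge2$, and let $\mu$ be a type of genus $g$ with positive
entries. Then $\cH(\mu)_\F$ is smooth, and specialization gives a
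bijection between the connected components in characteristic zero and
in characteristic $p$. The components are the following.

For $g\ge4$:
\begin{itemize}
\item if $\mu=(2g-2)$, or if $\mu=(g-1,g-1)$ with $g$ odd, there are
three: the hyperelliptic locus, and the even and the odd parts of its
complement;
\item if $\mu=(g-1,g-1)$ with $g$ even, there are two: the
hyperelliptic locus and its complement;
\item for any other $\mu$ with even entries there are two: the even
part and the odd part;
\item in all remaining cases there is exactly one.
\end{itemize}

For $g=3$ and $\mu=(4)$ or $(2,2)$ there are two: the hyperelliptic
locus and the odd part. For all other types with $g\le3$ there is
exactly one.
\end{Theorem}

The same list over $\CC$ is the content of Theorems~1 and~2
of~\cite{KZ}, and this is the form in which we use them. The bound
$p\ge g$ is optimal in every genus: the list is wrong for \emph{each}
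smaller prime.

\begin{Theorem}
\label{th:sharp}
Let $p<g$. The hyperelliptic locus is not open in $\cH(\mu)_\F$, and so
is not a connected component, in each of the following cases:
\begin{itemize}
\item $\mu=(2g-2)$ and $p\nmid 2g-1$;
\item $\mu=(g-1,g-1)$ and $p\nmid 2g$.
\end{itemize}
At least one of the two cases always applies.
\end{Theorem}

For $p<g$ the strata can be singular. Nevertheless, they never have
components of excess dimension.

\begin{Theorem}
\label{th:flat}
For every type $\mu$ the stack $\cH(\mu)$ is flat over $\Z$, and its
fibers are local complete intersections of pure dimension $N(\mu)+1$.
Every point of $\cH(\mu)_\F$ lifts to a point of $\cH(\mu)$ over a
finite extension of $W$. If $\mu$ is holomorphic, then $\cH(\mu)_\F$ is
nonempty.
\end{Theorem}

\begin{Remark}
We do not determine the components for $p<g$. In particular, our
results leave open whether the list of Theorem~\ref{th:main} describes
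the \emph{irreducible} components in every odd characteristic.
\end{Remark}

\subsection{Plan of the proof}

In Section~\ref{s:local} the Cartier operator takes the place of period
coordinates. It gives the dimension of all strata, a criterion of
smoothness, and the derivatives of residues.

To prove Theorem~\ref{th:main} we must show that a component in
characteristic zero does not break into pieces modulo $p$. We take the
normalization of its closure in $\Mbar_{g,n}$. By the connectedness
theorems of Zariski and Grothendieck, if there were several pieces, two
of them would meet along a boundary divisor of the special fiber. It is
therefore enough to understand the boundary in codimension one.

This is done in Section~\ref{s:toolkit}. For $p\ge g$ there are three
kinds of boundary divisors. Two are familiar from characteristic zero,
and our model is smooth at their general points. The third exists only
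for $p\le2g-2$, and may have several local branches of the stratum
passing through it. We show that these branches belong to one
component, by finding a special point of the divisor where the local
equation is an Eisenstein polynomial.

Section~\ref{s:comp} completes the proofs. Theorem~\ref{th:sharp}
follows from a dimension count for exact differentials, whose
hyperelliptic part is carried out in Appendix~\ref{a:hyp}.

\section{Local structure determined by the Cartier operator}
\label{s:local}

The Cartier operator acts on the rational differentials of a smooth
curve over $\F$. In a local coordinate it is given by
$$
\Car\Big(\sum_i a_iz^i\,dz\Big)=\sum_j a_{pj+p-1}^{1/p}\,z^j\,dz .
$$
It is additive, its kernel consists of the exact differentials $df$,
and it satisfies $\Car(f^p\theta)=f\Car(\theta)$ and
$\Car(f^{p-1}df)=df$. We set
$$
D_r=\sum_i\lfloor k_i/p^r\rfloor P_i\qquad(r\ge0).
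$$

\subsection{Dimension of the strata}

\begin{Proposition}
\label{pr:dim}
For every $\mu$ the stack $\cP(\mu)$ is flat over $\Z$, and its fibers
are local complete intersections of pure dimension $N(\mu)$.
\end{Proposition}

\begin{proof}
The stack $\cP(\mu)$ is locally defined by $g$ equations in
$\cM_{g,n}$. For holomorphic $\mu$, the stack $\cH^{num}(\mu)$ is
locally defined by $2g-2$ equations in the complement of the zero
section of the Hodge bundle over $\cM_{g,n}$. Hence all assertions
follow once we know that the fibers of $\cP(\mu)$ have dimension at
most $N(\mu)$. This is known in characteristic zero, so we work over
$\F$.

Let $B$ be an irreducible component of $\cP(\mu)_\F$ with its reduced
structure. Choose a smooth point $(C,P_1,\dots,P_n)$ of $B$ near which
all the functions $h^0(D_r)$ are constant; only finitely many divisors
$D_r$ occur. Let $\omega$ have divisor $D$, and let
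$\xi\in H^1(T_C(-\sum P_i))$ be tangent to $B$. By the theorem on
cohomology and base change, every $f\in H^0(D_r)$ extends to the first
order deformation given by $\xi$. So the class
$\xi(f)\in H^1(\cO(D_r))$ vanishes. By Serre duality, $\xi$ annihilates
the quadratic differential $\eta\,df$ for every
$\eta\in H^0(K_C(-D_r))$. Since $D\ge p^rD_r$, we may take
$\eta=f^{p^r-1}\omega$. Thus the conormal space of $B$ contains
$\omega\cdot V_r$ for all $r$, where
$$
V_r=\operatorname{span}\{f^{p^j-1}df:\ 0\le j\le r,\ f\in H^0(D_j)\},
\qquad V_{-1}=0 .
$$

The operator $\Car^r$ kills $V_{r-1}$ and sends $f^{p^r-1}df$ to $df$.
The kernel of $d$ on $H^0(D_r)$ consists of the $p$-th powers of the
elements of $H^0(D_{r+1})$. Therefore
$$
\dim V_r-\dim V_{r-1}\ge h^0(D_r)-h^0(D_{r+1}).
$$
We have $h^0(D_0)=g$. For large $r$ the number $h^0(D_r)$ equals $1$ if
$\mu$ is holomorphic and $0$ otherwise. Summing over $r$, we see that
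$B$ has codimension at least $g-1$, respectively $g$, in $\cM_{g,n}$.
This is the required bound.
\end{proof}

\subsection{Tangent spaces, residues and Cartier coefficients}

Suppose that $\omega$ is regular at a point $P$ with local coordinate
$z$. Its \emph{Cartier coefficient} at $P$ is
$$
c(\omega,P)=\Res_P(z^{-p}\omega),
$$
the coefficient of $z^{p-1}dz$. A change of coordinate
$z\mapsto az+\dots$ multiplies it by $a^{-p}$, over any base of
characteristic $p$. So for $k_i\ge0$ the coefficient $c(\omega,P_i)$ is
a section of a line bundle on $\cP(\mu)_\F$.

\begin{Lemma}
\label{lm:tangent}
The tangent space of $\cH^{num}(\mu)_\F$ at $(C,\omega)$ has dimension
$2g-2+n+h^0(D_1)$. It admits a surjection $u\mapsto\Theta_u$ onto
$H^0(K_C(-D_1))$ with the following properties. The derivative of
$\Res_{P_i}\omega$ along $u$ is $(\Res_{P_i}\Theta_u)^p$. If $k_i\ge0$
and $c(\omega,P_i)=0$, then the derivative of $c(\omega,P_i)$ along $u$
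is $(\Res_{P_i}z^{-1}\Theta_u)^p$.
\end{Lemma}

\begin{proof}
Trivialize a first order deformation of the pointed curve on an affine
cover. It is glued by vector fields $\xi_{\alpha\beta}$ vanishing at
the marked points. The deformed differential is locally
$\omega+\varepsilon\theta_\alpha$, where $\theta_\alpha$ is a section
of $K_C(-D)$ and
$\theta_\beta-\theta_\alpha=d\langle\xi_{\alpha\beta},\omega\rangle$.
As in characteristic zero (cf.~\cite{BCGGM2}), the tangent space is
therefore $\mathbb H^1$ of the complex
$$
\cO\big(-D-\textstyle\sum P_i\big)\xrightarrow{\ d\ }K_C(-D).
$$
This complex has $\mathbb H^0=0$ and Euler characteristic
$-(2g-2+n)$. The local formula for $\Car$ shows that it identifies the
cokernel sheaf of $d$, semilinearly, with $K_C(-D_1)$. Sheaves on a
curve have no $H^2$. Hence $\mathbb H^1$ surjects onto
$H^0(K_C(-D_1))$ by $\Theta_u=\Car(\theta_\alpha)$, and $\mathbb H^2$
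has dimension $h^1(K_C(-D_1))=h^0(D_1)$. The two derivatives are
$\Res\theta_\alpha$ and $\Res z^{-p}\theta_\alpha$, and the local
formula expresses them as stated.
\end{proof}

We call a type \emph{small} if the sum of its positive entries is less
than $2p$. In this case the positive part of $D_1$ has degree at most
one. A holomorphic type is small exactly when $p\ge g$.

\begin{Lemma}
\label{lm:small}
Let $\mu$ be small.
\begin{enumerate}
\item[(a)] The stack $\cP(\mu)_\F$ is smooth.
\item[(b)] Let $I$ be a nonempty proper subset of the set of poles.
Suppose that $\sum_{P\in I}\Res_P\omega$ vanishes identically on a
component of $\cP(\mu)_\F$. Then $g=0$, there are exactly two poles,
both have order at most $p$, and some $k_i\ge p$.
\item[(c)] Suppose that all entries of $\mu$ are less than $p$, that
$k_i\ge0$, and that either $g\ge1$ or there are at least two poles.
Then $c(\omega,P_i)$ has nonzero differential at each of its zeroes. In
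particular, it does not vanish identically on any component.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) If $\mu$ is holomorphic, then $g\ge1$, and so $h^0(D_1)=1$. Suppose
that $\mu$ is meromorphic and $h^0(D_1)\neq0$. Then $D_1$ is a principal
divisor of the form $P_i-P_j$. So $g=0$, $k_i\ge p$, and the only
negative entry is $k_j\ge-p$. This contradicts $\deg D=-2$. In both
cases Lemma~\ref{lm:tangent} gives a tangent space of dimension
$N(\mu)+1$, and Proposition~\ref{pr:dim} applies.

(b) By Lemma~\ref{lm:tangent} the functional $\sum_{P\in I}\Res_P$
vanishes on $H^0(K_C(-D_1))$. By Serre duality, the ad\`ele equal to
$1$ at the points of $I$ and to $0$ elsewhere has trivial class in
$H^1(\cO(D_1))$. This gives a rational function $f$ whose poles are
bounded by the positive part of $D_1$, which equals $1$ on $I$ and $0$
at the other poles of $\omega$. At a pole of $\omega$ of order $b$ it
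takes this value with multiplicity at least $\lceil b/p\rceil$. The
function $f$ is nonconstant, so it has degree one. All the assertions
follow.

(c) Here $-D_1$ is effective, and its support is the set of poles. The
hypothesis implies that some section of $K_C(-D_1)$ does not vanish at
$P_i$. Apply Lemma~\ref{lm:tangent}.
\end{proof}

\section{Preparation of a degeneration toolkit}
\label{s:toolkit}

In this section $\mu$ is a holomorphic type of genus $g\ge1$, possibly
with zero entries, and $N=N(\mu)$.

\subsection{Limits of differentials}
\label{ss:limits}

Let $(A,\fm)$ be a complete noetherian local ring with residue field
$\F$, and let $C$ be a stable pointed curve over $A$ with closed fiber
$X$. Denote by $X_v$ the normalized components of $X$, and by
$X_v^\circ\subset X_v$ the complement of the preimages of the nodes.
The completed local ring of $C$ at a node has the form
$A[[x,y]]/(xy-t)$ with $t\in\fm$. There the relative dualizing sheaf
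$K_C$ is generated by $dx/x=-dy/y$.

Modulo any power of $\fm$, we can glue the formal discs with the
coordinates $x$ to the open subscheme of $C$ supported on $X_v^\circ$.
The result is a smooth proper deformation of $X_v$. The residue theorem
for this curve gives, in the limit,
\begin{equation}
\label{eq:res}
\sum_{Q\in X_v\setminus X_v^\circ}\Res_Q\sigma=0
\end{equation}
for every relative differential $\sigma$ regular on the formal
neighborhood of $X_v^\circ$. Here $\Res_Q\sigma\in A$ is the
coefficient of $dx/x$ in the Laurent expansion at $Q$. This expansion
may have infinitely many negative terms, tending to zero.

\begin{Lemma}
\label{lm:twist}
Suppose that $A$ is a normal domain, that the generic fiber of $C$ is
smooth, and that it carries a differential $\omega$ with divisor $D$.
\begin{enumerate}
\item[(a)] For each $v$ there is an element $\lambda_v$ of the fraction
field of $A$ such that $\lambda_v^{-1}\omega$ generates $K_C(-D)$ at
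all points of $X_v^\circ$.
\item[(b)] Consider a node $xy=t$, with $x$ a coordinate on $X_v$ and
$y$ a coordinate on $X_w$. There are an integer $\kappa$ and a unit $U$
of $A[[x,y]]/(xy-t)$ such that
$$
\omega=\lambda_v\,x^\kappa\,U\,\frac{dx}{x},\qquad
\lambda_w\in\lambda_v\,t^\kappa A^\times .
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The scheme $C$ is normal. The divisor of $\omega$, viewed as a
rational section of $K_C(-D)$, is a Cartier divisor which misses the
generic fiber. At the points of $X_v^\circ$ the curve is smooth over
$A$, and the height one primes of $A$ remain prime in the local rings
of $C$. So along $X_v^\circ$ our divisor is the pullback of a Weil
divisor on $\Spec A$. The latter is principal by faithful flatness.

(b) Put $A'=A[[x,y]]/(xy-t)$ and write
$\omega=\lambda_v\varphi\,dx/x$. The prime divisors of $\Spec A'$ over
a height one prime $\fp$ of $A$ are $\fp A'$ if $t\notin\fp$, and
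$(\fp,x)$, $(\fp,y)$ if $t\in\fp$. By (a), $\varphi$ is a unit at the
prime $(\fm,y)$. So its divisor involves only the primes $(\fp,x)$ with
$t\in\fp$.

For such a prime let $e_\fp$ be the order of $t$ at $\fp$. At
$(\fp,x,y)$ we have the surface singularity $xy=t$ over a discrete
valuation ring. There the class of $(\fp,x)$ has order exactly $e_\fp$,
and $x$ has divisor $e_\fp\cdot(\fp,x)$. Hence the order of $\varphi$
along $(\fp,x)$ is $e_\fp\kappa_\fp$ for an integer $\kappa_\fp$.

Choose $\fp$ with minimal $\kappa_\fp=:\kappa$, and put
$U=x^{-\kappa}\varphi$. Then $U\in A'$ by normality. The zero set of
its image in the domain $A'/(\fp,y)=(A/\fp)[[x]]$ lies in the
irreducible divisor $x=0$, but does not contain the generic point
$(\fp,x,y)$ of this divisor. By the principal ideal theorem, $U$ is a
unit. The formula for $\lambda_w$ follows from
$x^\kappa=t^\kappa y^{-\kappa}$.
\end{proof}

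\begin{Definition}
In the situation of Lemma~\ref{lm:twist}, let $\omega_v$ be the
reduction of $\lambda_v^{-1}\omega$ on $X_v$. We call $(X,\{\omega_v\})$
a \emph{limit} of type $\mu$. We denote by $\mu_v$ the list of orders
of $\omega_v$ at the marked points and the preimages of the nodes.
\end{Definition}

The orders at the two branches of a node are $\kappa-1$ and
$-\kappa-1$, and $X_v$ is a point of $\cP(\mu_v)_\F$. We say that a
component $X_v$ is holomorphic or meromorphic according to $\mu_v$.

\begin{Lemma}
\label{lm:limit}
Every limit has the following properties.
\begin{enumerate}
\item[(a)] The sum of the positive entries of each $\mu_v$ is at most
$2g-2$.
\item[(b)] At a node with both branches on $X_v$, the differential
$\omega_v$ has simple poles with opposite residues.
\item[(c)] If all nodes on $X_w$ join it to a single other component
$X_v$, then the residues of $\omega_v$ at these nodes add up to zero.
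\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Take the union of the components $X_w$ with
$\lambda_v/\lambda_w\in A$, and let $Y$ be its connected component
containing $X_v$. At a node joining $Y$ to the rest of $X$, the order
on the side of $Y$ is nonnegative. Indeed, otherwise
Lemma~\ref{lm:twist}(b) would put the other branch in $Y$. Add up the
degrees of the $\omega_w$ over $Y$. We find that the orders at these
nodes and at the marked points of $Y$ have sum $2p_a(Y)-2\le2g-2$. By
Lemma~\ref{lm:twist}(b) again, a node at which $\omega_v$ vanishes
leads out of $Y$. So every zero of $\omega_v$ is counted in this sum.

(b) Here $t^\kappa$ is a unit, so $\kappa=0$. The residues are opposite
because $dx/x=-dy/y$.

(c) At each node the residues of $\omega$ computed in $x$ and in $y$
are opposite. Apply~\eqref{eq:res} to $\lambda_w^{-1}\omega$ on $X_w$,
multiply by $\lambda_w/\lambda_v$, and reduce modulo $\fm$.
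\end{proof}

\subsection{The boundary in codimension one}

\begin{Proposition}
\label{pr:boundary}
For any $p$, the singular curves underlying limits of type $\mu$ lie in
a closed subset of $(\Mbar_{g,n})_\F$ of dimension at most $N-1$. If
$p\ge g$, then outside a closed subset of dimension at most $N-2$ every
singular limit is of one of the following kinds.
\begin{enumerate}
\item[I.] The curve $X$ is irreducible and has one node.
\item[II.] The curve $X$ has two smooth components, a meromorphic one
$X_0$ and a holomorphic one $X_1$, meeting in $s\ge1$ nodes.
\item[III.] The curve $X$ is a chain $X_1\cup X_0\cup X_2$ of smooth
curves with two nodes. The curve $X_0$ is rational and carries a marked
point with $k_i\ge p$. For $j=1,2$ the differential $\omega_j$ is
holomorphic and has order $\kappa_j-1$ at the node, where
$1\le\kappa_j<p$.
\end{enumerate}
In these three cases $\prod_v\cP(\mu_v)_\F$ is smooth of dimension
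$N-1$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lm:limit}(a) there are finitely many possibilities for
the dual graph together with the types $\mu_v$. Fix one, with $a$
vertices, $b$ edges and $m$ meromorphic vertices. The genera of the
components add up to $g-b+a-1$, and there are $n+2b$ special points on
them. By Proposition~\ref{pr:dim},
$$
\dim\prod_v\cP(\mu_v)_\F=2(g-b+a-1)-2a+(n+2b)-m=N-m .
$$
Every node has a pole on at least one branch. So $m\ge1$, which proves
the first assertion.

Let $p\ge g$. All $\mu_v$ are then small, and the product is smooth by
Lemma~\ref{lm:small}(a). We may assume that $m=1$. Let $X_0$ be the
meromorphic component; every node lies on it. Divide the poles of
$\omega_0$ into blocks, one for each self-intersection of $X_0$ and one
for each holomorphic component. By Lemma~\ref{lm:limit}, the residues
in each block add up to zero.

If there is only one block, we are in case I or II. Suppose that there
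are several. We may discard the components of $\cP(\mu_0)_\F$ on which
the residue conditions are not satisfied identically, since they
contribute a set of dimension at most $N-2$. For the other components,
Lemma~\ref{lm:small}(b) shows that we are in case III.
\end{proof}

\begin{Example}
For $\mu=(2g-2)$, in case III we have $\kappa_1+\kappa_2=2g-2$ and
$\omega_0=z^{-\kappa_1-1}(z-1)^{-\kappa_2-1}dz$. The residues are
$\pm\binom{\kappa_1+\kappa_2}{\kappa_1}$. They are nonzero in
characteristic zero, so that such a chain is not a limit there. They do
vanish when $\kappa_1,\kappa_2<p\le2g-2$.
\end{Example}

\subsection{Limits of the first two kinds}
\label{ss:I-II}

Let $R$ be a discrete valuation ring finite over $W$, such that all
components of the generic fiber of $\cP(\mu)_R$ are geometrically
irreducible. Let $B$ be one of these components, and let
$\widetilde B$ be the normalization of its closure in
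$(\Mbar_{g,n})_R$. It is proper and flat over $R$, of relative
dimension $N$.

Let $b$ be an $\F$-point of $\widetilde B$, and let $A$ be the
completed local ring at $b$ of an \'etale chart. By excellence, $A$ is
a normal domain of dimension $N+1$. So $b$ determines a limit
$(X,\{\omega_v\})$. Let $S$ be the base of the universal deformation of
the pointed curve $X$ over $R$. The map $\Spec A\to S$ is finite, and
birational onto its image.

\begin{Lemma}
\label{lm:I-II}
Let $p\ge g$. If the limit at $b$ is of kind I or II, then
$\widetilde B$ is smooth over $R$ at $b$.
\end{Lemma}

\begin{proof}
It is enough to factor $\Spec A\to S$ through the spectrum $Z$ of a
complete local $R$-algebra whose special fiber has tangent space of
dimension at most $N$. Indeed, we then get a finite homomorphism
$R[[z_1,\dots,z_N]]\to A$. It is injective because $\dim A=N+1$. It is
birational because its image contains the image of $\cO(S)$. Hence it
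is an isomorphism.

We shall take for $Z$ the locus where a line bundle of multidegree zero
is trivial. This is a closed subscheme of the base, since the
generalized Jacobian of a nodal family is separated.

\emph{Kind I.} Let $Z\subset S$ be the locus where $K_C(-D)$ is
trivial. By Lemma~\ref{lm:twist}, $\Spec A$ maps to $Z$. The tangent
vectors to $Z_\F$ which preserve the node form a subspace of
codimension at most one. Normalizing the curve embeds this subspace in
the tangent space of $\cP(k_1,\dots,k_n,-1,-1)_\F$, which has dimension
$N-1$.

\emph{Kind II.} Write the nodes of the universal curve as
$x_ey_e=t_e$, $1\le e\le s$, with $x_e$ a coordinate on $X_1$. The
$t_e$ are part of a system of coordinates on $S$. Let $\kappa_e\ge1$ be
the exponents given by Lemma~\ref{lm:twist}, let $\ell$ be their least
common multiple, and put $a_e=\ell/\kappa_e$. By the same lemma, the
ratios
$$
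u_e=t_e^{\kappa_e}/t_1^{\kappa_1}
$$
are units of $A$.

Give $t_e$ the weight $a_e$. Since $\gcd(a_e)=1$, the lattice of
Laurent monomials in the $t_e$ has a basis $\tau,w_1,\dots,w_{s-1}$,
where $\tau$ has weight one and the $w_i$ have weight zero. The
$\ell$-th power of a monomial of weight $j$ lies in
$t_1^{j\kappa_1}A^\times$. By normality, $\tau\in\fm$ and
$w_i\in A^\times$. Replace the coordinates $t_e$ on $S$ by $\tau$ and
$w_i^{\pm1}$, and complete at the image of the closed point of
$\Spec A$. We obtain a factorization $\Spec A\to T\to S$. On $T$, each
$t_e$ is a unit times $\tau^{a_e}$, and each $u_e$ is a monomial in the
$w_i$.

The monomials $u_2,\dots,u_s$ generate a sublattice of index
$\kappa_1\cdots\kappa_s/\ell$ in the lattice of monomials of weight
zero. We claim that this index is prime to $p$. For $s=1$ it equals
$1$. For $s\ge2$ the genus of $X_1$ is at most $g-s+1$, so that
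$$
\sum\kappa_e\le 2(g-s+1)-2+s<2p .
$$
Thus at most one $\kappa_e$ is divisible by $p$, and the claim follows.
Consequently $du_2,\dots,du_s$ span the same space as
$dw_1,\dots,dw_{s-1}$.

On the curve over $T$ consider the Cartier divisor $V$ with local
equations $1$ along $X_1^\circ$, $t_1^{\kappa_1}$ along $X_0^\circ$,
and $x_e^{\kappa_e}$ at the $e$-th node. These equations are compatible
because
\begin{equation}
\label{eq:glue}
x_e^{\kappa_e}/t_1^{\kappa_1}=u_e\,y_e^{-\kappa_e}.
\end{equation}
Let $Z\subset T$ be the locus where $\cL=K_C(-D-V)$ is trivial. By
Lemma~\ref{lm:twist}, $\lambda_1^{-1}\omega$ trivializes $\cL$ over
$A$. So $\Spec A$ maps to $Z$.

Consider a tangent vector to $Z_\F$ on which $d\tau$ vanishes. It
preserves all nodes. Restricting $\cL$ to the two components, we see
that it gives a tangent vector to $\cP(\mu_0)_\F\times\cP(\mu_1)_\F$.
Suppose that the latter vector is zero. Then the pointed curve is not
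deformed. By~\eqref{eq:glue}, the bundle $\cL$ is deformed only through
the factors $u_e$ in its gluing at the nodes. It stays trivial, and
$u_1=1$, so all $du_e$ vanish on our vector. Hence so do all $dw_i$,
and the vector is zero. The tangent space of $Z_\F$ therefore has
dimension at most $1+(N-1)$.
\end{proof}

\subsection{Zeroes of the Cartier coefficient}

The next lemma provides the special point needed for limits of kind
III. For the type $(0)$ in genus one, the Cartier coefficient is the
Hasse invariant, and the lemma asserts the existence of a supersingular
elliptic curve.

\begin{Lemma}
\label{lm:zero}
If $2g\le p$, then $c(\omega,P_1)$ has a zero on every component of
$\cP(\mu)_\F$.
\end{Lemma}

\begin{proof}
Let $Y$ be a normal projective variety with a finite surjection onto
the closure of the component in $(\Mbar_{g,n})_\F$. Let $C\to Y$ be the
stable curve, and let $\omega$ be a differential with divisor $D$ on
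its generic fiber. Forget $P_2,\dots,P_n$ and stabilize, obtaining
$C'\to Y$. Let $\psi$ be the cotangent line bundle of $C'$ along $P_1$.

Near the section $P_1$ of $C'$, the divisor of $\omega$ is the sum of
the effective divisor $D$ and the pullback of a divisor $E$ on $Y$. By
Lemma~\ref{lm:twist}(a), $E$ is Cartier. Its equation at a point of $Y$
is $\lambda_v$, where $X_v$ is the component which maps birationally
onto the component of the fiber of $C'$ containing $P_1$. Hence the
coefficients of $z^{k_1}dz$ and of $z^{p-1}dz$ in $\omega$ are regular
sections
$$
c_0\in H^0\big(Y,\psi^{k_1+1}(-E)\big),\qquad
c\in H^0\big(Y,\psi^{p}(-E)\big).
$$
The section $c_0$ has no zeroes over the locus of smooth curves.

We claim that $c$ vanishes somewhere on $Y$. Otherwise $c_0/c$ is a
regular section of $\psi^{k_1+1-p}$, where $k_1+1\le2g-1<p$. Then
$\deg\psi\le0$ on every smooth complete curve $\Gamma\to Y$ which meets
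the locus of smooth curves. Filter the Hodge bundle on $\Gamma$ by the
order of vanishing at $P_1$ on the generic fiber. The successive
quotients embed in positive powers of $\psi$, so the Hodge bundle has
degree at most zero.

On the other hand, the underlying unpointed curve varies on $Y$: for
$g\ge2$ because $N>n$, and for $g=1$ because $\cP(\mu)=\cM_{1,n}$. So
we can choose $\Gamma$ on which it varies. The determinant of the Hodge
bundle is ample on the minimal compactification of $\mathcal A_g$
\cite[V.2]{FC}. By the Torelli theorem it has positive degree on
$\Gamma$. This contradiction proves the claim.

The zero set of $c$ thus has dimension at least $N-1$. Suppose that it
contains no smooth curve. All $k_i$ are less than $p$, so there are no
limits of kind III. At a limit of kind I or II, the value of $c$ is the
Cartier coefficient of $\omega_v$ at a special point of $X_v$. This
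point is $P_1$, unless $P_1$ lies on a rational component with a single
node; in that case it is the node, on the holomorphic component. In all
cases $X_v$ has positive genus or $\omega_v$ has at least two poles.
The zeroes of $\omega_v$ have order at most $2g-2<p$. By
Lemma~\ref{lm:small}(c), the vanishing of $c$ is a nontrivial condition
on each component of $\prod_v\cP(\mu_v)_\F$. By
Proposition~\ref{pr:boundary} the zero set of $c$ then has dimension at
most $N-2$, a contradiction.
\end{proof}

\subsection{Limits of the third kind}

\begin{Lemma}
\label{lm:III}
Let $p\ge g$. Fix types $\mu_0,\mu_1,\mu_2$ as in case III and an
irreducible component $Q$ of $\prod_v\cP(\mu_v)_\F$. At most one
component of $\cP(\mu)_\F$ contains the image of $Q$ in its closure in
$(\Mbar_{g,n})_\F$.
\end{Lemma}

\begin{proof}
Let $q_j\in X_j$, $j=1,2$, be the points glued to $X_0$. We may assume
that $X_1$ has genus at most $g/2\le p/2$. All zeroes of $\omega_1$ and
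$\omega_2$ have order less than $p$, because $\kappa_j<p$ and the only
marked point with $k_i\ge p$ lies on $X_0$. By Lemmas~\ref{lm:zero}
and~\ref{lm:small}(c) there is a point $X$ of $Q$ at which
\begin{equation}
\label{eq:special}
c(\omega_1,q_1)=0,\qquad dc(\omega_1,q_1)\ne0,\qquad
c(\omega_2,q_2)\ne0 .
\end{equation}
We show that the closure of $\cP(\mu)_\F$ has at most one formal branch
at $X$.

Let $S$ be the base of the universal deformation of $X$ over $\F$.
Write the nodes as $x_jy_j=t_j$, with $y_j$ a coordinate on $X_0$. Let
$V$ be the Cartier divisor with local equations $1$ along $X_0^\circ$,
$t_j^{-\kappa_j}$ along $X_j^\circ$, and $y_j^{-\kappa_j}$ at the
$j$-th node. Let $Z=\Spec A\subset S$ be the locus where $K_C(-D-V)$ is
trivial. Every branch of the closure of the stratum lies in $Z$. A line
bundle on a chain of curves is trivial if and only if it is trivial on
each of them. So $A/(t_1,t_2)$ is the completed local ring of $Q$ at
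$X$, which is regular of dimension $N-1$.

Over $A$, the deformation of $X_0$ described in
Section~\ref{ss:limits} is a projective line. Choose on it a coordinate
$z$ equal to $0$ and $1$ at the centers of the two discs, and to
$\infty$ at the marked point with $k_i\ge p$. Multiplying $y_j$ by a
unit and $x_j$ by its inverse, we may assume that $y_1=z$ and
$y_2=z-1$.

A trivialization of $K_C(-D-V)$ over $A$ consists of differentials
$\sigma_v$ with divisor $D$ along the $X_v^\circ$, and of units $U_j$
at the nodes, such that at the $j$-th node
$$
\sigma_0=y_j^{-\kappa_j}U_j\,\frac{dy_j}{y_j},\qquad
\sigma_j=-x_j^{\kappa_j}U_j\,\frac{dx_j}{x_j}.
$$
Expand $U_j$ in the monomials $1,x_j^m,y_j^m$, $m\ge1$. Put
$\alpha_j=p-\kappa_j>0$. Let $r_j\in A$ be the coefficient of
$y_j^{\kappa_j}$, and $c_j\in A$ the coefficient of $x_j^{\alpha_j}$.
Using $x_jy_j=t_j$, we find at the $j$-th node
$$
\Res\sigma_0=r_j,\qquad
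\Res(y_j^p\sigma_0)=c_jt_j^{\alpha_j},\qquad
\Res\sigma_j=-t_j^{\kappa_j}r_j .
$$
The differential $z^p\sigma_0$ is regular along $X_0^\circ$, and
$z^p=y_1^p=1+y_2^p$. Applying~\eqref{eq:res} to $z^p\sigma_0$ and to
$\sigma_2$, we get
$$
c_1t_1^{\alpha_1}+c_2t_2^{\alpha_2}+r_2=0,\qquad t_2^{\kappa_2}r_2=0 .
$$
On a branch of the closure of the stratum $t_2$ is not identically
zero. So every branch satisfies
\begin{equation}
\label{eq:III}
c_1t_1^{\alpha_1}+c_2t_2^{\alpha_2}=0 .
\end{equation}

Modulo $(t_1,t_2)$, the element $-c_j$ is the Cartier coefficient of
$\sigma_j$ at $q_j$. By~\eqref{eq:special}, $c_2$ is a unit, and
$c_1/c_2$ is part of a regular system of parameters of $A/(t_1,t_2)$.
Hence there is a surjection
$$
\F[[T_1,T_2,z_1,\dots,z_{N-1}]]\to A,\qquad
T_j\mapsto t_j,\quad z_1\mapsto c_1/c_2 .
$$
By~\eqref{eq:III}, all branches lie in the hypersurface
$T_2^{\alpha_2}+z_1T_1^{\alpha_1}=0$. Its equation is a Weierstrass
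polynomial in $T_2$ which is Eisenstein at the prime $z_1$. So the
hypersurface is irreducible, of dimension $N$. Each branch has
dimension $N$, and therefore coincides with it.
\end{proof}

\section{Connected components of the strata}
\label{s:comp}

\subsection{Lifting to characteristic zero}

\begin{proof}[Proof of Theorem~\ref{th:flat}]
The first assertion follows from Proposition~\ref{pr:dim}. It implies
the second, since every $\F$-point of a flat $W$-scheme of finite type
lifts over a finite extension of $W$.

Let $\mu$ be holomorphic. The stratum is nonempty over $\CC$, so we can
form a stack $\widetilde B$ as in Section~\ref{ss:I-II}. Its special
fiber is nonempty of dimension $N$, and finite over
$(\Mbar_{g,n})_\F$. By the first assertion of
Proposition~\ref{pr:boundary}, some of its points are smooth curves.
They belong to $\cP(\mu)_\F$.
\end{proof}

\subsection{The range $p\ge g$}

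We need the following case of the local connectedness theorem
\cite[Exp.~XIII, Th.~2.1]{G}.

\begin{Thm}[A.~Grothendieck]
Let $A$ be a complete noetherian local domain of dimension $N+1$, and
let $\pi$ be a nonzero element of its maximal ideal. If $\Spec A/(\pi)$
is the union of two closed subsets neither of which contains the other,
then their intersection has dimension at least $N-1$.
\end{Thm}

Let $p\ge g$, and let $R$ and $\widetilde B$ be as in
Section~\ref{ss:I-II}. By Proposition~\ref{pr:dim} and
Lemma~\ref{lm:small}(a), the stack $\cP(\mu)_R$ is smooth over $R$.
Therefore the part $B_R$ of $\widetilde B$ lying over $\cM_{g,n}$ is a
connected component of $\cP(\mu)_R$, and every connected component
arises in this way from a unique $B$.

\begin{Proposition}
\label{pr:irr}
The special fiber of $B_R$ is nonempty and irreducible.
\end{Proposition}

\begin{proof}
The special fiber $\widetilde B_\F$ has pure dimension $N$. By
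Proposition~\ref{pr:boundary}, the special fiber of $B_R$ is dense in
it. The coarse space of $\widetilde B$ is normal and proper over $R$,
with geometrically irreducible generic fiber. By Zariski's
connectedness theorem, $\widetilde B_\F$ is connected.

Suppose that $\widetilde B_\F$ is reducible. Apply Grothendieck's
theorem to the completed local ring of $\widetilde B$ at a point where
two components meet, taking for $\pi$ a uniformizer of $R$. We find two
distinct irreducible components $Y_1,Y_2$ of $\widetilde B_\F$ whose
intersection contains an irreducible closed set $\Delta$ of dimension
$N-1$.

The stack $\widetilde B$ is not smooth over $R$ at any point of
$\Delta$. So all points of $\Delta$ give singular limits, and by
Lemma~\ref{lm:I-II} none of these is of kind I or II. The image of
$\Delta$ in $(\Mbar_{g,n})_\F$ is closed and irreducible of dimension
$N-1$. By Proposition~\ref{pr:boundary}, it is the closure of the image
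of some $Q$ as in Lemma~\ref{lm:III}. But the images of $Y_1$ and $Y_2$
are the closures of two distinct components of $\cP(\mu)_\F$, and both
contain the image of $\Delta$. This contradicts Lemma~\ref{lm:III}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Smoothness follows from Lemma~\ref{lm:small}(a). By
Proposition~\ref{pr:irr}, the connected components of $\cP(\mu)_R$
correspond bijectively both to those of its geometric generic fiber and
to those of its special fiber. Passing to a $\mathbb G_m$-torsor does
not change the components, and the bijections commute with the
permutations of the marked points. So the same holds for $\cH(\mu)_R$.
The geometric generic fiber has the same components as $\cH(\mu)_\CC$,
and these are given by the theorem of Kontsevich and Zorich.

It remains to compare the invariants. For $g=2$ there is nothing to
check. Let $g\ge3$, so that $p$ is odd. The parity, when defined, is
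constant on each component of $\cH(\mu)_R$ by Mumford's theorem. The
hyperelliptic locus is closed in $\cH(\mu)_R$, so the reduction of the
hyperelliptic component is contained in the hyperelliptic locus over
$\F$. Conversely, every point of the latter lifts to the hyperelliptic
component: lift the polynomial $f$ in~\eqref{eq:hyp}.
\end{proof}

\subsection{The range $p<g$}

For a holomorphic type $\mu$ put
$$
e(\mu)=g-1+n+\sum_i\lfloor k_i/p\rfloor .
$$

\begin{Lemma}
\label{lm:exact}
The exact differentials form a closed subset of $\cH(\mu)_\F$, and all
its irreducible components have dimension at least $e(\mu)$.
\end{Lemma}

\begin{proof}
The total space of the Hodge bundle over $(\cM_{g,n})_\F$ has dimension
$4g-3+n$. The relative Cartier operator is a linear map from this
bundle to its Frobenius pullback. So exactness is expressed locally by
$g$ equations. In an exact differential the coefficients of
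$z^{pj-1}dz$ vanish. Thus vanishing to order $k_i$ at $P_i$ requires
only $k_i-\lfloor k_i/p\rfloor$ further equations. Subtracting the
total number of equations from $4g-3+n$ gives $e(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
By Proposition~\ref{pr:hyp} below, the exact differentials in the
hyperelliptic locus form a nonempty set of dimension at most
$e(\mu)-\lfloor(g-1)/p\rfloor$. For $p<g$ this is less than $e(\mu)$.
By Lemma~\ref{lm:exact}, every neighborhood of such a differential in
$\cH(\mu)_\F$ contains points outside the hyperelliptic locus. Finally,
$p$ cannot divide both $2g-1$ and $2g$.
\end{proof}

\appendix

\section{Exact differentials on hyperelliptic curves}
\label{a:hyp}

We call a polynomial $F(x)$ \emph{exact} if $F\,dx$ is exact. This
means that the coefficients of $x^{pj-1}$ vanish for
$1\le j\le\lfloor(\deg F+1)/p\rfloor$.

\begin{Lemma}
\label{lm:poly}
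Let $0\le b_1,\dots,b_r<p$ and $b=\sum b_i$. The tuples of distinct
elements $(\alpha_1,\dots,\alpha_r)\in\F^r$ for which
$F=\prod(x-\alpha_i)^{b_i}$ is exact form a set which is empty or has
dimension $r-\lfloor(b+1)/p\rfloor$.
\end{Lemma}

\begin{proof}
We may omit the indices with $b_i=0$. If $p\mid b+1$, the set is empty,
since $F$ is monic. Otherwise all the relevant coefficients are in
degrees less than $b$, and we show that they have independent
differentials.

The derivatives $\partial F/\partial\alpha_i$ span the space $L$ of
polynomials of degree less than $b$ divisible by
$\prod(x-\alpha_i)^{b_i-1}$. Let $G$ be any polynomial of degree less
than $b$. Since $b_i<p$, its Taylor expansion modulo
$(x-\alpha_i)^{b_i-1}$ has a primitive. By the Chinese remainder
theorem there is a polynomial $H$ of degree less than $b$ with
$G-H'\in L$. The polynomials $G$ and $G-H'$ have the same coefficients
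of $x^{pj-1}$. So these coefficients take arbitrary values on $L$.
\end{proof}

\begin{Proposition}
\label{pr:hyp}
Let $g\ge2$. Suppose that $\mu=(2g-2)$ and $p\nmid2g-1$, or that
$\mu=(g-1,g-1)$ and $p\nmid2g$. Then the exact differentials in the
hyperelliptic locus of $\cH(\mu)_\F$ form a nonempty set of dimension
at most $e(\mu)-\lfloor(g-1)/p\rfloor$.
\end{Proposition}

\begin{proof}
\emph{Odd characteristic.} Let $d=2g+n$ be the degree of $f$
in~\eqref{eq:hyp}, and put $m=(p-1)/2$. Since $dx/y=y^{-p}f^m\,dx$, the
differential is exact if and only if $f^m$ is exact. Let $E$ be the set
of all monic $f$ of degree $d$, squarefree or not, for which $f^m$ is
exact. It is defined by
$$
\rho=\lfloor(dm+1)/p\rfloor
$$
equations. Our hypothesis says that $p\nmid d-2$, or equivalently that
$p\nmid dm+1$. Hence $x^d\in E$, and $\dim E\ge d-\rho$.

Consider the polynomials in $E$ with $r$ distinct roots of
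multiplicities $e_1,\dots,e_r$. Write $me_i=pq_i+b_i$ with
$0\le b_i<p$. Removing a factor which is a $p$-th power does not affect
exactness. By Lemma~\ref{lm:poly}, these polynomials form a set of
dimension at most
$$
r-\Big(\rho-\sum q_i\Big)=d-\rho-\sum(e_i-1-q_i).
$$
We have $q_i<e_i/2$. So $e_i-1-q_i$ is zero for $e_i=1$ and positive
for $e_i\ge2$. It follows that $E$ contains squarefree polynomials, and
that they form a set of dimension $d-\rho$.

Translations of $x$ act with finite stabilizers and do not change the
point of the stratum. So the exact differentials in the hyperelliptic
locus form a nonempty set of dimension at most $d-\rho-1$. Put
$u=(g-1)/p$. A direct computation gives
$$
\begin{array}{lll}
d=2g+1:&\quad d-\rho-1=g+\lfloor u+\tfrac12\rfloor,
&\quad e(\mu)=g+\lfloor2u\rfloor;\\[2pt]
d=2g+2:&\quad d-\rho-1=g+1+\lfloor u\rfloor,
&\quad e(\mu)=g+1+2\lfloor u\rfloor .
\end{array}
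$$
In both cases the difference is $\lfloor u\rfloor$.

\emph{Characteristic two.} Here $\mu=(2g-2)$ and $e(\mu)=2g-1$. Choose
functions $x$ and $y$ with poles only at $P_1$, of orders $2$ and
$2g+1$. After rescaling them, a point of the hyperelliptic locus takes
the form
$$
y^2+a(x)y=f(x),\qquad\omega=dx/a(x),
$$
where $a\ne0$, $\deg a\le g$, and $f$ is monic of degree $2g+1$. The
differential $\omega=a^{-2}\cdot a\,dx$ is exact if and only if $a$ is
a polynomial in $x^2$. An example is $\omega=dx$ on $y^2+y=x^{2g+1}$.

Such pairs $(a,f)$ depend on $(\lfloor g/2\rfloor+1)+(2g+1)$
parameters. The substitutions $x\mapsto x+\beta$, $y\mapsto y+r(x)$
with $\deg r\le g$ form a group of dimension $g+2$. They do not change
the point of the stratum, and the stabilizers are finite because they
consist of automorphisms of the curve. So the dimension is at most
$g+\lfloor g/2\rfloor=e(\mu)-\lfloor(g-1)/2\rfloor$.
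\end{proof}

\end{document}
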